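\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\ii}{\mathrm i}
\newcommand{\rd}{\mathrm d}
\newcommand{\e}{\varepsilon}
\newcommand{\1}{\mathbf 1}
\newcommand{\h}{\mathfrak h}
\newcommand{\cN}{\mathcal N}
\newcommand{\M}{\mathsf M}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\oo}{o}
\newcommand{\dt}[1]{\det\nolimits_{#1}}

\title{The Fermi edge singularity for Schr\"odinger operators}
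\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Mahan--Nozi\`eres--De Dominicis law (1967--69) for the X-ray
edge of a free Fermi gas, for bounded compactly supported potentials of any
strength and in any dimension. For a radial potential, and for all but
countably many Fermi energies, the spectral weight within $\e$ of the
threshold is equivalent to
\[
C\,\e^{\sum_j(\delta_j/\pi-q_j)^2},\qquad C>0,
\]
where $\delta_j$ is the phase shift in the $j$-th partial wave, not reduced
modulo $\pi$, and $q_j$ is the number of electrons added to that wave. Without
symmetry the weight is regularly varying, with an exponent given by Hopfield's
rule. Above the last energy where a phase shift reaches $\pm\pi/2$ we obtain
the formula of Yamada and Yosida.

The proof is a surgery on a Fredholm determinant, modelled on the approach of
Bourgade and Falconet to Fisher--Hartwig asymptotics. Large phase shifts come
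from finitely many states on the wrong side of the Fermi level, which we
classify by differentiating in the Fermi energy.
\end{abstract}

\tableofcontents

\section{Introduction}

When an X-ray photon removes a core electron from a metal, the conduction
electrons are suddenly exposed to the potential of the vacancy. They react by
creating an unbounded number of low energy excitations, and the spectrum
follows a power law at its threshold. This Fermi edge singularity was
predicted by Mahan \cite{Ma} and is tied to Anderson's orthogonality
catastrophe \cite{An}. In 1969 Nozi\`eres and De Dominicis \cite{ND} proposed
a formula for the exponent at arbitrary coupling, in terms of the phase shifts
at the Fermi energy. It has since become a basic example in the theory of
quantum impurities, see the review \cite{OT}, and \cite{AL} for its meaning in
conformal field theory.

\medskip

The mathematical object in question is a Fredholm determinant. Let $d\geq1$,
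let $V$ be real, bounded and compactly supported, and consider $H_0=-\Delta$
and $H=H_0+V$ on $\h=L^2(\R^d)$. Given a Fermi energy $E>0$, put
\[
h_0=H_0-E,\qquad h=H-E,\qquad P=\1(h_0<0),\qquad Q=\1(h<0).
\]
Fix a space $\Phi\subset\h$ of compactly supported functions, of finite
dimension $q\geq0$, and let $W=\Ran P+\Phi$. This is the Fermi sea of $H_0$
with $q$ added electrons: $q=0$ describes photoemission and $q=1$ absorption.
Writing $\dt W$ for the determinant of the compression to $W$, define
\begin{equation}\label{eq:Z}
Z(t)=\dt W\big(e^{-th}e^{th_0P}\big)=\int e^{-t\omega}\mu(\rd\omega),
\qquad t\geq0.
\end{equation}
This is the expectation of the perturbed many-body semigroup in the Slater
determinant of $W$, with energies measured from that of the unperturbed sea
\cite{CN}. The probability measure $\mu$ is the X-ray spectrum; its existence
is checked in the Appendix. Its threshold will be the shift of the ground
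state energy,
\[
\omega_0=\Tr(hQ-h_0P).
\]

Suppose first that $V$ is radial (even, if $d=1$). An orthonormal basis
$(Y_j)$ of spherical harmonics splits $\h$ into partial waves $\h_j$, and the
scattering matrix satisfies $S(\lambda)Y_j=e^{2\ii\delta_j(\lambda)}Y_j$. As
usual, $\delta_j$ is chosen continuous on $(0,\infty)$ and vanishing at
infinity.

\begin{theorem}\label{thm:radial}
Let $V$ be radial and $\Phi=\bigoplus_j\Phi_j$, where $\Phi_j\subset\h_j$ has
dimension $q_j$. For all but countably many $E>0$ there is $C>0$ such that
\begin{equation}\label{eq:ND}
Z(t)\underset{t\to\infty}{\sim}Ce^{-\omega_0t}\,t^{-\gamma},\qquad
\gamma=\sum_j\Big(\frac{\delta_j(E)}{\pi}-q_j\Big)^2 .
\end{equation}
Moreover $\mu$ is supported in $[\omega_0,\infty)$, and
$\mu([\omega_0,\omega_0+\e])\sim C\e^{\gamma}/\Gamma(1+\gamma)$ as $\e\to0$.
\end{theorem}

For $d=3$ and one added electron of angular momentum $l$, the theorem gives
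\[
\gamma-1=-\frac{2\delta_l}{\pi}+\sum_{k\geq0}(2k+1)\frac{\delta_k^2}{\pi^2},
\]
the absorption exponent of \cite{ND} for spinless electrons. With spin, one
multiplies $Z$ by a second determinant with $q=0$. There is no restriction on
the size or the sign of $V$, and $H$ may have bound states.

The derivation in \cite{ND} takes a separable potential and replaces the free
propagator by its long time approximation. For a contact interaction the
problem is a scalar Wiener--Hopf determinant, which Basor and Chen \cite{BC}
analysed by Fisher--Hartwig theory. For Schr\"odinger operators, rigorous work
has concentrated on the related static problem of the overlap of two ground
states. Gebert, K\"uttler, M\"uller and Otte \cite{GKMO} proved an upper bound
with exponent $\pi^{-2}\sum_j\arcsin^2|\sin\delta_j|$, and Gebert \cite{Ge}
found the exact exponent for a point interaction. Closest to our setting,
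Frank and Pushnitski \cite{FP} obtained the same upper bound for infinite
volume determinants with an energy cutoff, and noted that a single eigenvalue
can obstruct any lower bound. These upper bounds see the phase shifts only
modulo $\pi$. We know of no earlier proof of \eqref{eq:ND} for a nonzero
potential $V$.

\subsection{Potentials without symmetry}

For general $V$, the scattering matrix $S(E)$ is a unitary operator on
$\cN=L^2(\mathbb S^{d-1})$ and $S(E)-1$ is trace class. We call $E$
\emph{regular} if $-1$ is not an eigenvalue of $S(E)$. The other energies form
a bounded discrete subset of $(0,\infty)$. Let $E_*$ be the largest of them,
or $0$ if there is none. For regular $E$, the principal logarithm defines
\[
\Theta(E)=\frac1{2\pi\ii}\log S(E).
\]
Let $\theta_j\in(-\frac12,\frac12)$ be its eigenvalues, with multiplicity.
When $d\geq2$ they accumulate at $0$, and in the statement below we add
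infinitely many zeros to the list. Let ${\rm sf}(E)$ be the net number of
eigenvalues of $S(\lambda)$ that cross $-1$ anticlockwise as $\lambda$
decreases from $\infty$ to $E$. The \emph{Friedel sum} is
\[
\mathcal Q(E)=\Tr\Theta(E)+{\rm sf}(E).
\]
For radial $V$ it equals $\sum_j\delta_j(E)/\pi$.

\begin{theorem}\label{thm:general}
Let $V$ be real, bounded and compactly supported, and $\Phi$ as in
\eqref{eq:Z}.
\begin{enumerate}
\item[(i)] For every regular $E$ there is a slowly varying function $\ell>0$
such that
\[
Z(t)=e^{-\omega_0t}\,t^{-\gamma}\ell(t),\qquad
\mu([\omega_0,\omega_0+\e])\underset{\e\to0}{\sim}
\frac{\e^{\gamma}\ell(1/\e)}{\Gamma(1+\gamma)},
\]
where $\gamma\geq\Tr\Theta(E)^2$ is given by \eqref{eq:gamma}. The measure
$\mu$ has no mass below $\omega_0$. If $d=1$, then $\ell$ has a finite
positive limit.
\item[(ii)] For all but countably many $E$,
\[
\gamma=\sum_j\nu_j^2,\qquad \sum_j\nu_j=\mathcal Q(E)-q,
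\]
where the $\nu_j-\theta_j$ are integers, finitely many of them nonzero.
\item[(iii)] Let $q=0$. For all $E>E_*$ outside a discrete subset of
$(E_*,\infty)$, there is $C>0$ such that
\[
Z(t)\sim Ce^{-\omega_0t}\,t^{-\Tr\Theta(E)^2}.
\]
If $V$ has constant sign, this holds for every $E>E_*$.
\end{enumerate}
\end{theorem}

Part (ii) is Hopfield's rule \cite{Ho}: the exponent is the sum of the squared
charges displaced in the scattering channels. The integers $\nu_j-\theta_j$
are not read from $S(E)$, but from the finite dimensional spaces \eqref{eq:D}
below. The exponent in (iii) is the one found by Yamada and Yosida \cite{YY};
see \cite{MAB} for a Riemann--Hilbert derivation in the physics literature.
Formally, $Z$ is a Wiener--Hopf determinant whose symbol has a jump. Such
asymptotics are known for Toeplitz matrices with finite blocks and vanishing
index \cite{BEV}. Here the symbol is operator valued, its index is arbitrary,
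and a large part of the work is to show that the amplitude does not vanish.

Remarks \ref{rem:exc} and \ref{rem:slow} show that both the exceptional
energies and the function $\ell$ are needed in general. Our results concern
the integrated spectral weight. We do not obtain pointwise asymptotics for the
density of $\mu$, and we say nothing at energies that are not regular.

\subsection{Outline}

The potential acts during a time interval of length $t$, whose two ends behave
like Fisher--Hartwig singularities. We follow the surgery by which Bourgade
and Falconet \cite{BF} treat space-time singularities for the unitary Brownian
motion: separate the local part of each singularity from its long range part,
decouple with a multiplicative error, and compare with an exactly solvable
case. (An earlier separation principle, for Toeplitz determinants, is due to
Basor \cite{Ba}.) In our setting the steps are: 1) cut the pair of Fermi seas
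into a dilation invariant part and a trace class remainder; 2) factor out
finitely many states, so that what is left is a determinant of operators
bounded below by $1$; 3) show that the remainder decouples into a constant,
and compute the dilation invariant part; 4) put back the states removed in 2).

\medskip

\noindent\emph{Decoupling.} As in \cite{BF}, the error is multiplicative
because we pass to self-adjoint operators with a spectral gap. Dilation
invariance replaces the loop equations and the Selberg integral. That $P-Q$ is
modelled on the Carleman operator is due to Pushnitski \cite{Pu1}, and
formulas for wave operators modulo compact operators appear in \cite{KR}; we
need such a description modulo trace class. The graph coordinates in step 2)
are those of \cite{SW}. This is Section \ref{sec:surgery}, and it produces the
exponent $\Tr\Theta(E)^2$.

\medskip

\noindent\emph{Excess states.} Put $\h_-=\Ran Q$ and $\h_+=\ker Q$. The states
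removed in step 2) are the \emph{excess particles} and \emph{excess holes}
\begin{equation}\label{eq:D}
D_+=W\cap\h_+,\qquad D_-=W^\perp\cap\h_- .
\end{equation}
In Section \ref{sec:excess} we show that their spectral densities continue
analytically around $E$, with monodromy given by $S$. This fixes their decay
rates up to integers. In Section \ref{sec:moving} we vary $E$. Outside a
countable set, the derivative in $E$ of an excess state that vanishes at the
Fermi level is again an excess state, and no channel holds both a particle and
a hole. Together with an index theorem of Pushnitski \cite{Pu2}, these two
rules yield the integers. The theorems are proved in Section \ref{sec:proofs}.

\section{Preliminaries}

\paragraph{Basic notations.}
We write $A\equiv B$ if $A-B$ is trace class, and $\|\cdot\|_1$, $\|\cdot\|_2$
for the trace and Hilbert--Schmidt norms. The orthogonal projection on a
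closed subspace $L$ is $\Pi_L$, and $\dt L(A)=\det(\Pi_LA|_L)$, which is $1$
if $L=0$. The distance between subspaces is $\|\Pi_L-\Pi_{L'}\|$. The
resolvents are $R_0(z)=(H_0-z)^{-1}$ and $R(z)=(H-z)^{-1}$. Powers are defined
with the principal logarithm. For an energy $\lambda$ we always write
$x=\lambda-E$, and $\1_\pm$ is the indicator of $\pm x>0$. Finally
$\rho_t=e^{-t|h|/2}$.

\subsection{Scattering theory}

The map $\mathcal F_0:f\mapsto f^0$, where
\[
f^0(\lambda)(\eta)=2^{-1/2}\lambda^{(d-2)/4}(2\pi)^{-d/2}
\int e^{-\ii\sqrt\lambda\,\eta\cdot y}f(y)\rd y,\qquad\eta\in\mathbb S^{d-1},
\]
is unitary from $\h$ to $L^2(\R_+;\cN)$ and diagonalizes $H_0$. Let $G$ be the
indicator of a centred ball containing the supports of $V$ and of the elements
of $\Phi$, and let $F(\lambda)f=(Gf)^0(\lambda)$. Expanding the exponential
shows that $F$ is holomorphic on $\re z>0$ with trace class values. We use the
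following standard facts, see \cite[Chapters 1, 6, 7 and 9]{Ya}.

\begin{enumerate}
\item[(S1)] The operator $GR_0(z)G$ is compact and continues holomorphically
across $(0,\infty)$ from either half-plane. Its norm tends to $0$ as
$\re z\to+\infty$, uniformly in $\im z\neq0$. The operator $1+GR_0(z)V$ is
invertible for nonreal $z$ and for $z=\lambda\pm\ii0$, $\lambda>0$. We denote
by $T(z)=GT(z)G$ the continuation of $V(1+GR_0(z)V)^{-1}$ from $\im z>0$ to a
neighbourhood of $(0,\infty)$.
\item[(S2)] The map $\mathcal F:f\mapsto\hat f$ given by
\[
\hat f(\lambda)=f^0(\lambda)-F(\lambda)T(\lambda)GR_0(\lambda+\ii0)f,
\]
with boundary values in $L^2_{\rm loc}$, vanishes on
$\h_{\rm p}=\Ran\1(H\leq0)$. It is unitary from $\h_{\rm p}^\perp$ to
$L^2(\R_+;\cN)$ and diagonalizes $H$.
\item[(S3)] The scattering matrix is the restriction to $(0,\infty)$ of
$S(z)=1-2\pi\ii F(z)T(z)F(\bar z)^*$, and $\|S(\lambda)-1\|\to0$ as
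$\lambda\to\infty$.
\item[(S4)] The operator $GP$ is trace class, and $\phi(H)\equiv\phi(H_0)$ for
$\phi\in\mathscr C_c^\infty(\R)$.
\end{enumerate}

By (S3) and the analytic Fredholm theorem, the energies that are not regular
do form a bounded discrete set. From now on $E$ is regular. We fix
$\kappa<\frac12$ and $0<a<\min(1,E)/6$ such that, near the closure of the disc
$\D=\{|z-E|<3a\}$, the functions $T(z)$ and
$\Theta(z)=\frac1{2\pi\ii}\log S(z)$ are holomorphic and
$\|\Theta(z)\|\leq\kappa$. We abbreviate $\Theta=\Theta(E)$. We also fix an
even smooth function $0\leq\chi(x)\leq1$, supported in $(-a,a)$ and equal to
$1$ on $[-a/2,a/2]$.

Through $\mathcal F$ and the variable $x$ we regard $\h$ as a subspace of
$L^2(\R;\cN)\oplus\h_{\rm p}$. On the first summand $h$ extends as
multiplication by $x$.

We have $GR_0(z)f=\int F(\lambda)^*f^0(\lambda)(\lambda-z)^{-1}\rd\lambda$.
Replacing $F(\lambda)^*$ by $F(\bar z)^*$ changes this by a bounded operator
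which is holomorphic across $(0,\infty)$. Hence, for $z\in\D\setminus\R$,
\begin{equation}\label{eq:cauchy}
-F(z)T(z)GR_0(z)f=\frac{S(z)-1}{2\pi\ii}\int
\frac{f^0(\lambda)}{\lambda-z}\rd\lambda+r(z)f,
\end{equation}
where $r(z):\h\to\cN$ is trace class and holomorphic near $\overline\D$.

\subsection{Mellin multipliers}

We identify both $L^2(\R_\pm,\rd x;\cN)$ with $L^2(\R,\rd s;\cN)$ by
$f\mapsto e^{s/2}f(\pm e^s)$, and denote by $\M_k$ the Fourier multiplier in
$s$ with symbol $k(\xi)$. It may act from either half-line to either
half-line, and it commutes with the dilations
\[
\mathcal U_tf(x)=t^{-1/2}f(x/t).
\]
We extend $\mathcal U_t$ by the identity on $\h_{\rm p}$. Fix an eigenbasis of
$\Theta$. Let $\mathscr M$ be the algebra of symbols $k={\rm diag}(k_j)$ in
this basis such that every Schwartz seminorm of $k_j$ is summable in $j$. For
$k\in\mathscr M$ put $\Op(k)=\chi\M_k\chi$. Let $\sigma=\1_{s<0}$, and call a
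bounded function $g$ a \emph{step} if $g-\sigma=\OO(s^{-2})$ at infinity. Thus
$\chi$ and $\rho_t$, $t>0$, are steps.

\begin{lemma}\label{lem:trace}
(i) Let $k\in\mathscr M$. If $|g(s)|\leq(1+s^2)^{-1}$, then
$\|g\M_k\|_1\leq C_k$ and $\Tr g\M_k=\frac1{2\pi}\int g\cdot\int\Tr k$. If
$g,g'$ are steps, then $g\M_kg'\equiv\sigma\M_k\equiv\M_k\sigma$. In
particular $\Op(k)\Op(k')\equiv\Op(kk')$.

(ii) Let $r$ be holomorphic near $\overline\D$, with values in the trace class
operators from a Hilbert space to $\cN$. Then $f\mapsto\chi\,r(\cdot)f$ is
trace class. So is the integral operator with kernel
$\chi\,r(\lambda,\lambda')\chi$, for such a function of two variables. If $r$
acts on $\cN$ and $r(E)=0$, then $\chi r\M_k$ is trace class for every scalar
Schwartz function $k$.
\end{lemma}

\begin{proof}
For scalar $k$, the bound in (i) is the Birman--Solomyak estimate
\cite[Theorem 4.5]{Si}, and the trace is the integral of the kernel on the
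diagonal. The commutator $[\sigma,\M_k]$ consists of two Hankel operators with
Schwartz kernels, so it is trace class. The trace norms are controlled by
seminorms of $k$, and we sum over $j$.

For (ii), expand $r=\sum_nr_nx^n$ with $\|r_n\|_1\leq C(3a)^{-n}$. The $n$-th
term is the tensor product of $r_n$ with a scalar operator of trace norm
$\OO(a^n)$. This operator has rank one in the first case, and it is
$\chi x^n\M_k$ with $n\geq1$ in the last. Kernels are treated with a double
series.
\end{proof}

\section{Surgery on the determinant}\label{sec:surgery}

\subsection{The two Fermi seas modulo trace class}

Write $\Pi=\Pi_W$ and $Q^\perp=1-Q$, and define
\[
p(\xi)=\frac{\sin^2\pi\Theta}{\cosh^2\pi\xi}.
\]
Since $\sum_j|\theta_j|<\infty$, we have $p\in\mathscr M$. Also
$0\leq p\leq\sin^2\pi\kappa<1$.

\begin{proposition}\label{prop:model}
There is $\beta\in\mathscr M$ with $\beta^*\beta=p(1-p)$ such that, in the
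decomposition $\h=\h_-\oplus\h_+$,
\[
\Pi-Q\equiv P-Q\equiv
\begin{pmatrix}-\Op(p)&\Op(\beta^*)\\ \Op(\beta)&\Op(p)\end{pmatrix}.
\]
In particular $hQ-h_0P$ is trace class.
\end{proposition}

\begin{proof}
\emph{First step: localization in energy.} The operator $\Pi-P$ has finite
rank. On the spectra of $h_0$ and $h$, the function $(1-\chi^2)\1_-$ agrees
with an element of $\mathscr C_c^\infty$. So (S4) gives
\[
P-Q\equiv\chi(h_0)P\chi(h_0)-\chi(h)Q\chi(h)\equiv\chi(h)(P-Q)\chi(h).
\]
Let $\mathsf C$ be the orthogonal projection of $L^2(\R;\cN)$ with kernel
$\frac1{2\pi\ii}(x'-x-\ii0)^{-1}$, let $A$ be multiplication by
$S(\lambda)-1$, and put $U=1+A\mathsf C$. By (S2), \eqref{eq:cauchy} and Lemma
\ref{lem:trace}(ii), we have $\chi\mathcal F\equiv\chi U\mathcal F_0$, and
also $\chi U\1_{x<-E}\equiv0$. Therefore
\[
P-Q\equiv\chi\,(U\1_-U^*-\1_-)\,\chi .
\]

\emph{Second step: freezing the scattering matrix.} Put $c=\1_-\mathsf C\1_-$
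and $b=\1_+\mathsf C\1_-$, so that $c^2+b^*b=c$. Expanding,
\[
U\1_-U^*-\1_-=(ScS^*-c)+Ab+b^*A^*+A(bc+cb^*+bb^*-b^*b)A^* .
\]
The first bracket is the restriction to $x,x'<0$ of the holomorphic kernel
$\frac{S(\lambda)S(\lambda')^{-1}-1}{2\pi\ii(\lambda'-\lambda)}$, so it
contributes a trace class operator. In the variable $s$, the operators $b$ and
$c$ are the convolutions with $\frac{\ii}{4\pi\cosh(s/2)}$ and
$\frac1{4\pi\ii(\sinh(s/2)-\ii0)}$. Their symbols are
\[
b(\xi)=\frac{\ii}{2\cosh\pi\xi},\qquad c(\xi)=\frac{1-\tanh\pi\xi}{2}.
\]
Every remaining term contains $b$ or $b^*$, hence a Schwartz multiplier. By
Lemma \ref{lem:trace}(ii) we may replace $A$ by $A_0=S(E)-1$ in these terms.
Now $A_0A_0^*=-(A_0+A_0^*)=4\sin^2\pi\Theta$, which gives the diagonal blocks.
The lower left block has symbol $\beta=A_0b(1+cA_0^*)$, and
$(1+cA_0)(1+cA_0^*)=1-c(1-c)A_0A_0^*=1-p$.

For the last assertion, take $\phi\in\mathscr C_c^\infty$ with $\phi(x)=x$ on
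$[-E-\|V\|_\infty,0]$. Then $hQ-h_0P\equiv\phi(h)(Q-P)$ by (S4). This is trace
class by Lemma \ref{lem:trace}(i), because $\phi(0)=0$.
\end{proof}

\begin{corollary}\label{cor:graph}
The spaces $D_\pm$ have finite dimension. There is a bounded operator
$X:\h_-\to\h_+$ whose graph $W_0=(1+X)\h_-$ satisfies, with orthogonal sums,
\[
W\oplus D_-=W_0\oplus D_+=:\widetilde W .
\]
Moreover $X\equiv\Op(k)$, where $k=\beta(1-p)^{-1}\in\mathscr M$ satisfies
$1+k^*k=(1-p)^{-1}$.
\end{corollary}

\begin{proof}
Since $\|\Op(p)\|<1$, the operators $Q\Pi Q$ on $\h_-$ and
$1-Q^\perp\Pi Q^\perp$ on $\h_+$ are Fredholm. Their kernels are $D_-$ and
$D_+$. Define
\[
X=Q^\perp\Pi\,(Q\Pi Q+\Pi_{D_-})^{-1}.
\]
By Lemma \ref{lem:trace}(i) the inverse is $\equiv1+\Op(p(1-p)^{-1})$, so
$X\equiv\Op(k)$. Clearly $XD_-=0$ and $\Ran X\perp D_+$. If
$v\in\h_-\ominus D_-$, then $v+Xv=\Pi(Q\Pi Q+\Pi_{D_-})^{-1}v\in W$.
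Conversely, if $f\in W$, then $Qf\perp D_-$ and $f-(1+X)Qf\in W\cap\h_+$. Thus
$W=(1+X)(\h_-\ominus D_-)\oplus D_+$, and we add $D_-$ to both sides.
\end{proof}

\subsection{An exact factorization}

Put $X_t=\rho_tX\rho_t$ and $N_t=1+X_t^*X_t$. On $\h_-$ the operator $h$ is
bounded and $\rho_t$ is invertible. By Corollary \ref{cor:graph} and Lemma
\ref{lem:trace}(i),
\begin{equation}\label{eq:Xh}
XhQ\equiv0,\qquad X_t\equiv X,\qquad N_t\equiv N_0 .
\end{equation}
For a bounded operator $Y$ from negative to positive energies, and finite
dimensional spaces $K_+$ and $K_-$ of positive and negative energy states,
define
\[
\mathcal R(Y,K_+,K_-)=\dt{K_+}\big((1+YY^*)^{-1}\big)\,
\dt{K_-}\big((1+Y^*(1-\Pi_{K_+})Y)^{-1}\big).
\]
For fixed dimensions and bounded $\|Y\|$, this function is Lipschitz and lies
between two positive constants.

\begin{proposition}\label{prop:factor}
For every $t\geq0$,
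\[
Z(t)=e^{-\omega_0t}\,\det(N_tN_0^{-1})\,\dt{D_+}(\rho_t^2)\,
\dt{D_-}(\rho_t^2)\,\mathcal R(X_t,\rho_tD_+,\rho_tD_-).
\]
\end{proposition}

\begin{proof}
\emph{First step: the energy shift.} Let
\[
B=h_0P,\qquad B'=(1+X)hQ\Pi_{W_0}=(1+X)hN_0^{-1}(Q+X^*Q^\perp).
\]
The operator $B$ preserves $W$ and vanishes on $W^\perp$, and the same holds
for $B'$ and $W_0$. The four blocks of $B'-hQ$ are $h(N_0^{-1}-1)$,
$hN_0^{-1}X^*$, $XhN_0^{-1}$ and $XhN_0^{-1}X^*$. They are trace class by
\eqref{eq:Xh} and the identity $N_0^{-1}-1=-X^*XN_0^{-1}$. The traces of the
two diagonal blocks cancel by cyclicity. Hence $\Tr(B'-B)=\omega_0$, and
differentiating in $t$ gives
\begin{equation}\label{eq:shift}
\det(e^{-tB'}e^{tB})=e^{-\omega_0t}.
\end{equation}

\emph{Second step: Schur complements.} Let $A_L$ be the compression of
$e^{-th}$ to $L$. It is boundedly invertible for $L=W_0$, since
$\langle v+Xv,e^{-th}(v+Xv)\rangle\geq\|v\|^2$. Then $A_{\widetilde W}$ is
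Fredholm and positive definite, so it is invertible, and so is $A_W$. Block
triangular factorization in the two decompositions of $\widetilde W$ gives
\[
Z(t)=\det(A_{\widetilde W}e^{tB})\,\dt{D_-}(A_{\widetilde W}^{-1}),\qquad
\det(A_{\widetilde W}e^{tB'})=\det(A_{W_0}e^{tB'})\,\det\Sigma,
\]
where $\Sigma$ is the Schur complement of $A_{W_0}$, an operator on $D_+$.

The space $e^{-th/2}W_0$ is the graph of $X_t$. So for $f\in D_+$,
\[
\langle f,\Sigma f\rangle=\min_{w\in W_0}\|e^{-th/2}(f+w)\|^2
=\langle\rho_tf,(1+X_tX_t^*)^{-1}\rho_tf\rangle .
\]
The space $e^{-th/2}\widetilde W$ is the orthogonal sum of $\rho_tD_+$ and of
the graph of $(1-\Pi_{\rho_tD_+})X_t$. For $g\in D_-$ we have
$g=e^{-th/2}\rho_tg$, so
\[
\langle g,A_{\widetilde W}^{-1}g\rangle
=\sup_{w\in\widetilde W}
\frac{|\langle\rho_tg,e^{-th/2}w\rangle|^2}{\|e^{-th/2}w\|^2}
=\langle\rho_tg,(1+X_t^*(1-\Pi_{\rho_tD_+})X_t)^{-1}\rho_tg\rangle .
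\]
Thus $\det\Sigma\cdot\dt{D_-}(A_{\widetilde W}^{-1})$ is the product of the
last three factors in the statement.

\emph{Third step: the graph.} By \eqref{eq:shift}, it remains to compute
$\det(A_{W_0}e^{tB'})$. Conjugation by $1+X:\h_-\to W_0$ turns this operator
into
\[
N_0^{-1}(e^{-th}+X^*e^{-th}X)e^{th}
=(N_0^{-1}\rho_t^{-1}N_0\rho_t)\,(\rho_t^{-1}N_0^{-1}N_t\rho_t).
\]
The second factor has determinant $\det(N_tN_0^{-1})$. The determinant of the
first equals $1$ at $t=0$, and its logarithmic derivative is
\[
\tfrac12\Tr N_0^{-1}[|h|,X^*X]
=\tfrac12\Tr|h|(1-N_0^{-1})-\tfrac12\Tr(1-N_0^{-1})|h| .
\]
Both products are trace class by \eqref{eq:Xh}, so their traces agree
\cite[Corollary 3.8]{Si}.
\end{proof}

\subsection{Decoupling}

\begin{proposition}\label{prop:decoupling}
There is $C>0$ such that $\det(N_tN_0^{-1})\sim Ct^{-\Tr\Theta^2}$ as
$t\to\infty$.
\end{proposition}

\begin{proof}
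\emph{First step: separation of scales.} Extend $X$ by zero to
$L^2(\R_-;\cN)\oplus\h_{\rm p}$. Define the dilation covariant model
\[
K_t=\rho_t\M_k\rho_t=\mathcal U_t^*K_1\mathcal U_t:\
L^2(\R_-;\cN)\to L^2(\R_+;\cN),
\]
extended by zero on $\h_{\rm p}$, and let $N_t^\circ=1+K_t^*K_t$. By Lemma
\ref{lem:trace}(i), $X_1\equiv K_1\equiv K_t$. Since $\rho_t\to0$ strongly,
\begin{equation}\label{eq:XK}
\|X_t-K_t\|_1=\|\rho_{t-1}(X_1-K_1)\rho_{t-1}\|_1\to0 .
\end{equation}
Now write
\[
\det(N_tN_0^{-1})=\det\big(N_t(N_t^\circ)^{-1}\big)\,
\det\big(N_t^\circ(N_1^\circ)^{-1}\big)\,\det\big(N_1^\circ N_0^{-1}\big).
\]
The first factor tends to $1$, by \eqref{eq:XK} and $N^\circ_t\geq1$. The last
is a positive constant.

\emph{Second step: the model.} Let $t\geq1$ and $\alpha\in[0,1]$. Put
$\Xi_t=K_t^*K_t$ and $k_\alpha=k^*k(1+\alpha k^*k)^{-1}\in\mathscr M$. Lemma
\ref{lem:trace}(i) gives $(1+\alpha\Xi_1)\sigma\M_{k_\alpha}\equiv\Xi_1$, that
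is
\[
\Xi_1(1+\alpha\Xi_1)^{-1}=\sigma\M_{k_\alpha}+\text{(trace class)}.
\]
Conjugation by $\mathcal U_t$ changes $\Xi_1$ into $\Xi_t$ and $\sigma$ into
$\1_{s<-\log t}$. It does not change the trace of the remainder. Hence
\begin{align*}
\partial_\alpha\log\det\big((1+\alpha\Xi_t)(1+\alpha\Xi_1)^{-1}\big)
&=\Tr\big(\Xi_t(1+\alpha\Xi_t)^{-1}-\Xi_1(1+\alpha\Xi_1)^{-1}\big)\\
&=-\frac{\log t}{2\pi}\int\Tr k_\alpha(\xi)\rd\xi .
\end{align*}
Integrating over $\alpha$ and using $1+k^*k=(1-p)^{-1}$, we find that the
middle factor is $t^{-\sum_jI(\theta_j)}$, where
\[
I(\theta)=-\frac1{2\pi}\int
\log\Big(1-\frac{\sin^2\pi\theta}{\cosh^2\pi\xi}\Big)\rd\xi .
\]
This integral also appears in \cite{FP}. It equals $\theta^2$ for
$|\theta|<\frac12$, because $I(0)=0$ and
\[
I'(\theta)=\int\frac{\sin2\pi\theta}{\cosh2\pi\xi+\cos2\pi\theta}\rd\xi
=2\theta .\qedhere
\]
\end{proof}

\section{Excess states}\label{sec:excess}

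\subsection{Monodromy at the Fermi level}

A nonzero element of $\Phi$ cannot have a compactly supported Fourier
transform. So every $f\in D_+$ is uniquely $f=\psi+\varphi$ with
$\psi\in\Ran P$ and $\varphi\in\Phi$. For $f\in D_-$ we put $\psi=f$ and
$\varphi=0$. In both cases,
\begin{equation}\label{eq:supports}
f\in D_\pm\quad\Longrightarrow\quad
\psi^0=0\ \text{ for }\pm x>0,\qquad\hat f=0\ \text{ for }\pm x<0 .
\end{equation}
By (S1) and (S2), $\hat\varphi$ extends holomorphically to $\D$ and to the
quadrant $\re z>0$, $\im z>0$. For nonreal $z$ in these sets define
\begin{equation}\label{eq:u}
u_f(z)=\hat\varphi(z)-F(z)T(z)GR_0(z)\psi .
\end{equation}
This formula does not involve $E$. By \eqref{eq:cauchy} and the
Cauchy--Schwarz inequality,
\begin{equation}\label{eq:ubound}
\|u_f(z)\|\leq C|\im z|^{-1/2}(\|\psi\|+\|\varphi\|),\qquad
z\in\D\setminus\R .
\end{equation}

\begin{lemma}\label{lem:monodromy}
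For $f\in D_\pm$, the function $w_f(z)=(\pm(z-E))^{\pm\Theta(z)}u_f(z)$
extends holomorphically to $\D$. For almost every real $\lambda\in\D$,
\begin{align}
\hat f(\lambda)&=\1_\pm(x)\,|x|^{\mp\Theta(\lambda)}w_f(\lambda),
\label{eq:fhat}\\
\psi^0(\lambda)&=-\1_\mp(x)\,e^{-\ii\pi\Theta(\lambda)}
|x|^{\mp\Theta(\lambda)}w_f(\lambda).\label{eq:psi0}
\end{align}
The linear map $f\mapsto w_f$ is injective.
\end{lemma}

\begin{proof}
By (S2), \eqref{eq:cauchy} and the Plemelj formula, the boundary values of
$u_f$ in $L^2_{\rm loc}$ are
\[
u_f(\lambda+\ii0)=\hat f-\psi^0,\qquad u_f(\lambda-\ii0)=\hat f-S\psi^0 .
\]
We use \eqref{eq:supports}. For $\pm x>0$ both values equal $\hat f$, and the
prefactor in $w_f$ has no jump. For $\pm x<0$ they are $-\psi^0$ and
$-e^{2\pi\ii\Theta(\lambda)}\psi^0$. There the prefactor equals
$|x|^{\pm\Theta(\lambda)}e^{\ii\pi\Theta(\lambda)}$ from above and
$|x|^{\pm\Theta(\lambda)}e^{-\ii\pi\Theta(\lambda)}$ from below. So $w_f$ has
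no jump on either side of $E$, and \eqref{eq:fhat} and \eqref{eq:psi0} hold.

By Morera's theorem $w_f$ is holomorphic on $\D\setminus\{E\}$. By
\eqref{eq:ubound}, the integral of $\|w_f\|$ over $|z-E|=\e$ is
$\OO(\e^{1/2-\kappa})$. Hence all negative Laurent coefficients vanish.

If $w_f=0$, then $u_f$ vanishes in the whole quadrant, so $\hat f=\psi^0$ on
$(0,\infty)$. By \eqref{eq:supports} both functions vanish. Finally $f$ is
determined by $\hat f$ when $f\in D_+$, and by $\psi^0$ when $f\in D_-$.
\end{proof}

The proof does not use that $E$ is the centre of $\D$, so it applies with the
same disc to all nearby Fermi energies.

Let $D_\pm^m$ be the space of $f\in D_\pm$ such that $w_f$ vanishes at $E$ to
order at least $m$. For such $f$ let $c_m(f)$ be the coefficient of $(z-E)^m$
in $w_f$, and put
\[
L_\pm^m=c_m(D_\pm^m)\subset\cN .
\]
By injectivity, $L^m_\pm=0$ for $m$ larger than some $m_0$, and
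$\sum_m\dim L_\pm^m=\dim D_\pm$.

\subsection{Long time behaviour}

Let $L_\pm(t)=\bigoplus_{m\leq m_0}t^{\pm\Theta}L_\pm^m$, a subspace of
$\cN^{m_0+1}$.

\begin{proposition}\label{prop:asymp}
There is a Lipschitz function $\mathcal A$ of two subspaces of dimensions
$\dim D_\pm$, lying between two positive constants, such that as $t\to\infty$
\[
Z(t)\sim e^{-\omega_0t}\,t^{-\Tr\Theta^2}\,\mathcal A(L_+(t),L_-(t))
\prod_{\pm,m}t^{-(2m+1)\dim L^m_\pm}\,\dt{L^m_\pm}(t^{\pm2\Theta}).
\]
\end{proposition}

\begin{proof}
Define $\Lambda_\pm:\cN^{m_0+1}\to L^2(\R_\pm;\cN)$ by
\[
\Lambda_\pm(v_0,\dots,v_{m_0})=e^{-|x|/2}\sum_mx^m|x|^{\mp\Theta}v_m .
\]
In the channel $\theta_j$, the Gram matrix of $\Lambda_\pm$ is that of
$m_0+1$ independent functions, and it is continuous in
$\theta_j\in[-\kappa,\kappa]$. So $\Lambda_\pm$ is bounded above and below.

Choose right inverses of the maps $c_m$. They give an isomorphism
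$\iota:\bigoplus_mL_\pm^m\to D_\pm$. Let $v\in L^m_\pm$ and $f=\iota v$.
Duhamel's formula gives
$|x|^{\mp\Theta(\lambda)}-|x|^{\mp\Theta}=\OO(|x|^{1-\kappa}|\log|x||)$. So
\eqref{eq:fhat} implies
\[
\hat f(\lambda)=x^m|x|^{\mp\Theta}v+\OO(|x|^{m+1/2}\|v\|),\qquad0<\pm x<a .
\]
The energies $|x|\geq a$, including $\h_{\rm p}$, contribute an exponentially
small amount to $\rho_tf$. Therefore
\[
\mathcal U_t\rho_tf=t^{-m-1/2}\big(\Lambda_\pm t^{\pm\Theta}v
+\OO(t^{-1/2}\|v\|)\big),
\]
with $v$ placed in the $m$-th coordinate. Since
$\|t^{\pm\Theta}v\|\geq t^{-\kappa}\|v\|$ and $\kappa<\frac12$, the error is
relatively small:
\[
\mathcal U_t\rho_t\iota=(\Lambda_\pm+\oo(1))\circ
\bigoplus_mt^{-m-1/2}\,t^{\pm\Theta},
\]
where $\oo(1)$ is an operator on $L_\pm(t)$ whose norm tends to $0$. Taking
Gram determinants, we get for some constants $C_\pm>0$
\[
\dt{D_\pm}(\rho_t^2)\sim C_\pm\,\dt{L_\pm(t)}(\Lambda_\pm^*\Lambda_\pm)
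\prod_mt^{-(2m+1)\dim L^m_\pm}\,\dt{L^m_\pm}(t^{\pm2\Theta}).
\]
Moreover the distance from $\mathcal U_t\rho_tD_\pm$ to
$\Lambda_\pm L_\pm(t)$ tends to $0$. With \eqref{eq:XK} this gives
\[
\mathcal R(X_t,\rho_tD_+,\rho_tD_-)\sim
\mathcal R(K_1,\Lambda_+L_+(t),\Lambda_-L_-(t)).
\]
We conclude by Propositions \ref{prop:factor} and \ref{prop:decoupling}.
\end{proof}

What remains is linear algebra. Let $A$ be compact and self-adjoint on $\cN$,
and $L\subset\cN$ finite dimensional. Put
$L_{\leq\theta}=L\cap\Ran\1(A\leq\theta)$. Its dimension is a right continuous
step function of $\theta$, and we denote by $n_{L,A}(\theta)$ the jump at
$\theta$. These jumps add up to $\dim L$.

\begin{lemma}\label{lem:linear}
The function $t\mapsto\dt L(t^{2A})$ is regularly varying with index
$2\sum_\theta\theta\,n_{L,A}(\theta)$. For fixed $c>0$, the distance between
$(ct)^AL$ and $t^AL$ tends to $0$. If $L$ lies in a finite sum of eigenspaces
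of $A$, then $t^AL$ converges and $\dt L(t^{2A})$ is equivalent to a positive
multiple of a power of $t$.
\end{lemma}

\begin{proof}
At each jump choose a complement $L_\theta$ of
$\bigcup_{\theta'<\theta}L_{\leq\theta'}$ in $L_{\leq\theta}$, so that $L$ is
the direct sum of the $L_\theta$. For every $\e>0$ the projection
$\1(\theta-\e<A\leq\theta)$ is injective on $L_\theta$. Hence, for
$v\in L_\theta$ and $t\geq1$,
\[
\|t^Av\|\geq c_\e t^{\theta-\e}\|v\|,\qquad
\|\1(A\leq\theta-2\e)t^Av\|\leq t^{\theta-2\e}\|v\| .
\]
It follows that the restriction of $A-\theta$ to $t^AL_\theta$ tends to $0$ in
norm. So these spaces are asymptotically orthogonal, and $c^A$ acts on each as
$c^\theta+\oo(1)$. This proves the second claim, and the first follows from
$\dt L((ct)^{2A})/\dt L(t^{2A})=\dt{t^AL}(c^{2A})$. In the last case,
$t^{A-\theta}$ converges on $L_\theta$ to the injective map $\1(A=\theta)$.
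\end{proof}

We put $n^m_\pm(\theta)=n_{L^m_\pm,\pm\Theta}(\pm\theta)$. This counts the
excess states of order $m$ whose dominant channel has eigenvalue $\theta$. The
exponent in Theorem \ref{thm:general} is
\begin{equation}\label{eq:gamma}
\gamma=\Tr\Theta^2+\sum_{m,\theta}\Big((2m+1-2\theta)\,n_+^m(\theta)
+(2m+1+2\theta)\,n_-^m(\theta)\Big).
\end{equation}

\section{Varying the Fermi energy}\label{sec:moving}

\subsection{Selection rules}

We now display the dependence on $E$. The \emph{type} of a regular energy is
the family $(\dim D_\pm^m(E))_{\pm,m}$. We call $E$ \emph{generic} if it is
regular and is a limit of other energies of the same type. There are countably
many types, and a subset of $\R$ has countably many isolated points. Hence all
but countably many energies are generic.

\begin{proposition}\label{prop:rules}
If $E$ is generic, then
\begin{align}
&(m\mp\Theta)L^m_\pm\subset L_\pm^{m-1}\quad\text{for all }m\geq1,
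\label{eq:lower}\\
&\Big\langle v_-,\frac{\pi\Theta}{\sin\pi\Theta}\,v_+\Big\rangle=0
\quad\text{for all }v_\pm\in L^0_\pm .\label{eq:exclusion}
\end{align}
\end{proposition}

The proof rests on the following compactness property of difference quotients.

\begin{lemma}\label{lem:compact}
Let $E$ be regular, $\tau_n\to0$, $f_n\in D^m_\pm(E+\tau_n)$ and
$f\in D_\pm^m(E)$, with $f=0$ if $m=0$. Let $\e_n>0$ be such that
$v_n=(f_n-f)/\e_n$ is bounded and $\tau_n/\e_n\to\alpha\in\R$. Then a
subsequence of $v_n$ converges in norm to some $v\in D_\pm(E)$, and
\begin{equation}\label{eq:wv}
w_v(z)=-\alpha\,(m\mp\Theta)\,c_m(f)\,(z-E)^{m-1}+\OO(|z-E|^m).
\end{equation}
When $f=0$ and $\e_n=1$, we also have $w_{f_n}\to w_v$ uniformly near $E$
along this subsequence.
\end{lemma}

\begin{proof}
\emph{First step: away from the Fermi level.} For large $n$, the vectors $f$,
$f_n$ and $v_n$ lie in the closed space $\mathfrak g_\pm$, where
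\begin{align*}
\mathfrak g_+&=(\Ran\1(h_0<a/4)+\Phi)\cap\Ran\1(h>-a/4),\\
\mathfrak g_-&=\Ran\1(h_0>-a/4)\cap\Ran\1(h<a/4).
\end{align*}
On these spaces the decomposition into $\psi+\varphi$ is linear and bounded.
So \eqref{eq:u} defines for each nonreal $z\in\D$ a compact operator
$g\mapsto u_g(z)$ on $\mathfrak g_\pm$, which obeys \eqref{eq:ubound}.

The operator $1-\chi(h)$ is compact on $\mathfrak g_\pm$ too. Indeed it agrees
there with $\eta(h)$, where $\eta=(1-\chi)\1_\pm$. We have $\eta(h_0)\psi=0$,
and $\eta(h)-\eta(h_0)$ is compact by (S4).

Pass to a subsequence such that $v_n\to v$ weakly. The conditions on spectral
supports pass to the limit, as does orthogonality to $\Phi$, so
$v\in D_\pm(E)$. By compactness, $u_{v_n}(z)$ and $(1-\chi(h))v_n$ converge in
norm.

\emph{Second step: near the Fermi level.} Let
\[
\Omega_\tau(z)=(z-E-\tau)^m\,(\pm(z-E-\tau))^{\mp\Theta(z)} .
\]
The functions $y_n=\Omega_{\tau_n}^{-1}u_{f_n}$ and $y=\Omega_0^{-1}u_f$ are
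holomorphic on $\D$, and
\[
\frac{y_n-y}{\e_n}=\Omega_{\tau_n}^{-1}u_{v_n}
+\frac{\Omega_{\tau_n}^{-1}-\Omega_0^{-1}}{\e_n}\,u_f .
\]
At the nonreal points of the circle $|z-E|=2a$, the right-hand side converges
and is bounded by $C|\im z|^{-1/2}$. By Cauchy's formula, $(y_n-y)/\e_n$
converges locally uniformly inside the circle to a holomorphic function
$\dot y$. In the identity
\begin{equation}\label{eq:quotient}
u_{v_n}=\Omega_{\tau_n}\frac{y_n-y}{\e_n}
+\frac{\Omega_{\tau_n}-\Omega_0}{\e_n}\,y
\end{equation}
we let $n\to\infty$ and obtain
\[
u_v=\Omega_0\Big(\dot y-\alpha\,\frac{m\mp\Theta(z)}{z-E}\,y\Big).
\]
Since $y(E)=c_m(f)$, this proves \eqref{eq:wv} and the last assertion.

By \eqref{eq:fhat}, $\hat v_n$ is given on $|x|<a$ by the right-hand side of
\eqref{eq:quotient}, with $\Omega_\tau$ replaced by
$\Omega_\tau\1_{\pm(x-\tau)>0}$. This function is $\OO(|x-\tau|^{m-\kappa})$.
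If $m\geq1$ it is absolutely continuous in $\tau$, with derivative
$\OO(|x-\tau|^{-\kappa})$. Since $\kappa<\frac12$, it is a continuous function
of $\tau$ with values in $L^2(-a,a)$, and a $\mathscr C^1$ function if
$m\geq1$. If $m=0$, then $y=0$. In all cases $\chi\hat v_n$ converges in
$L^2$, and so $v_n\to v$ in norm.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rules}]
Let $E_n=E+\tau_n$ have the type of $E$, with $0\neq\tau_n\to0$. Apply Lemma
\ref{lem:compact} with $f=0$ and $\e_n=1$: every sequence of unit vectors in
$D^m_\pm(E_n)$ has a subsequence converging to an element of $D_\pm^m(E)$. The
dimensions agree, so $D^m_\pm(E_n)\to D^m_\pm(E)$. In particular, given
$f\in D_\pm^m(E)$, for large $n$ there are $f_n\in D^m_\pm(E_n)$ with
$f_n\to f$ and $f_n-f\perp D^m_\pm(E)$.

Let $m\geq1$ and $\e_n=\max(|\tau_n|,\|f_n-f\|)$. Along a subsequence
$\tau_n/\e_n\to\alpha$, and the lemma provides a limit $v\perp D^m_\pm(E)$. If
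$\alpha=0$, then $\|v\|=1$, and $v\in D^m_\pm(E)$ by \eqref{eq:wv}. This is
impossible. So $\alpha\neq0$, and \eqref{eq:wv} gives \eqref{eq:lower}.

Next let $f\in D_+(E)$ and $g\in D_-(E)$. We may assume that all $\tau_n$ have
the same sign. Put $E_n'=\min(E,E_n)$ and $E_n''=\max(E,E_n)$. Choose
$f_n=\psi_n+\varphi_n\in D_+(E_n'')$ and $g_n\in D_-(E_n')$ converging to $f$
and $g$. Their spectral supports for $H$ are disjoint and $g_n\perp\Phi$, so
$\langle g_n,\psi_n\rangle=0$. We compute this scalar product in the spectral
representation of $H_0$, where the supports overlap on $(E_n',E_n'')$ only.
With \eqref{eq:psi0} and $\lambda=E_n'+r|\tau_n|$ we find
\[
\int_0^1\Big\langle w_{g_n}(\lambda),
\Big(\frac r{1-r}\Big)^{\Theta(\lambda)}w_{f_n}(\lambda)\Big\rangle\rd r=0 .
\]
Let $n\to\infty$, using the last assertion of Lemma \ref{lem:compact}. Since
$\int_0^1r^\theta(1-r)^{-\theta}\rd r=\pi\theta/\sin\pi\theta$, we obtain
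\eqref{eq:exclusion}.
\end{proof}

\subsection{The Friedel sum rule}

For a Fredholm pair of projections let
$\ind(P,Q)=\dim(\Ran P\cap\ker Q)-\dim(\ker P\cap\Ran Q)$. We use two results
of Pushnitski. The first is \cite[Theorem 3.1]{Pu2}: for regular $E$,
\begin{equation}\label{eq:push1}
\ind(P,Q)=-{\rm sf}(E).
\end{equation}
For the second, let $J=1$ where $V\geq0$ and $J=-1$ elsewhere, and put
\[
\Upsilon(\lambda)=J+\re\big(|V|^{1/2}R_0(\lambda+\ii0)|V|^{1/2}\big).
\]
By \cite[Theorem 2.4]{Pu2}, if $\Upsilon(E)$ is invertible then
\begin{equation}\label{eq:push2}
\ind(P,Q)=\ind\big(\1(\Upsilon(E)<0),\1(J<0)\big),
\end{equation}
and this index is constant on intervals where $\Upsilon$ is invertible. This
second theorem is abstract. It assumes only that the perturbation is form
compact and that the sandwiched resolvent is uniformly norm continuous up to
the real axis, locally in energy. It therefore applies in each partial wave.

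\begin{lemma}\label{lem:friedel}
For regular $E$ we have $\dim D_--\dim D_+=\mathcal Q(E)-\Tr\Theta-q$. In the
setting of Theorem \ref{thm:radial}, with $\Theta Y_j=\theta_jY_j$,
\[
\dim(D_-\cap\h_j)-\dim(D_+\cap\h_j)=\delta_j(E)/\pi-\theta_j-q_j .
\]
\end{lemma}

\begin{proof}
The operator $Q:W\to\h_-$ has kernel $D_+$ and cokernel $D_-$. Since $\Ran P$
has codimension $q$ in $W$, its index is $\ind(P,Q)+q$. The first claim
follows from \eqref{eq:push1}.

For the second, restrict all operators to $\h_j$. We must show that
$\ind(P,Q)+[\delta_j(E)/\pi]=0$, where $[\cdot]$ is the nearest integer. For
large $E$ both terms vanish, by (S1) and \eqref{eq:push2}. In $\h_j$ the
imaginary part of the sandwiched resolvent is $\pi bb^*$, where
$b=|V|^{1/2}F(\lambda)^*Y_j$. By (S1) and (S3), $\Upsilon+\ii\pi bb^*$ is
invertible and
\[
e^{2\ii\delta_j}=1-2\pi\ii\langle b,(\Upsilon+\ii\pi bb^*)^{-1}b\rangle .
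\]
Where $\Upsilon$ is invertible, this reads
$\tan\delta_j=-\pi\langle b,\Upsilon^{-1}b\rangle$, and both terms are locally
constant.

If $\Upsilon(\lambda_0)$ is not invertible, its kernel is a line which is not
orthogonal to $b$, and $e^{2\ii\delta_j(\lambda_0)}=-1$. Such points are
therefore isolated. Near $\lambda_0$, let $\upsilon(\lambda)$ be the small
eigenvalue of $\Upsilon(\lambda)$. By \eqref{eq:push2}, the index is a
constant plus $\1_{\upsilon<0}$. On the other hand $\tan\delta_j$ is large and
has the sign of $-\upsilon$, so $[\delta_j/\pi]$ is a constant minus
$\1_{\upsilon<0}$. The sum is the same on both sides of $\lambda_0$.
\end{proof}

\subsection{Energies above $E_*$}

\begin{lemma}\label{lem:high}
Let $q=0$. Then $D_+=D_-=0$ for all $E>E_*$ outside a discrete subset of
$(E_*,\infty)$, and for all $E>E_*$ if $V$ has constant sign.
\end{lemma}

\begin{proof}
For $E>E_*$ we have ${\rm sf}(E)=0$, so $\dim D_+=\dim D_-$. A nonzero
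$g\in D_-$ lies in the domain of $H$ and satisfies
$\langle g,hg\rangle<0<\langle g,h_0g\rangle$. This is impossible if $V\geq0$.
In the same way $D_+=0$ if $V\leq0$. We turn to general $V$.

\emph{First step: a Toeplitz operator.} Let $\mathsf a(y)=1+GR_0(E+\ii y)V$,
acting on $G\h$. Denote by $\mathcal T(\mathsf a)$ the compression of
multiplication by $\mathsf a$ to the Hardy space $\mathcal H^2$ of the
half-plane $\re z>E$.

Let $g\in D_-$ and $\phi(z)=GR(z)g$. By (S1) and (S2), the part of $g$ with
energy near $E$ contributes to $\phi$ the Cauchy integral of an $L^2$ function
supported to the left of $E$. This belongs to $\mathcal H^2$ by Hilbert's
inequality. The rest contributes $\OO((1+|y|)^{-1})$. So
$\phi\in\mathcal H^2$. In the same way $\mathsf a\phi=GR_0(z)g$ belongs to the
Hardy space of $\re z<E$, so $\mathcal T(\mathsf a)\phi=0$. If $\phi=0$, then
$u_g=0$, hence $g=0$. Thus $D_-=0$ whenever $\mathcal T(\mathsf a)$ is
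invertible.

\emph{Second step: analytic Fredholm theory.} Put
\[
K=\mathsf a(0+)^{-1}\mathsf a(0-)-1
=-2\pi\ii\,\mathsf a(0+)^{-1}F(E)^*F(E)V .
\]
By (S3), $K$ has the same nonzero spectrum as $S(E)-1$. Since $E$ is regular,
$1+rK$ is invertible for all $r\in[0,1]$. Let $\zeta(y)=e^y\1_{y<0}$ and
$\mathsf a_1=1+\zeta K$. The scalar operator $\mathcal T(\zeta)$ is
self-adjoint with spectrum in $[0,1]$, so
$\mathcal T(\mathsf a_1)=1+\mathcal T(\zeta)\otimes K$ is invertible.

The symbol $\mathsf a_2=\mathsf a\mathsf a_1^{-1}$ is continuous and
invertible, and $\mathsf a_2-1$ is compact and vanishes at infinity. So the
Hankel operators of $\mathsf a_2^{\pm1}$ are compact. It follows that
$\mathcal T(\mathsf a_2)$ is Fredholm and that
$\mathcal T(\mathsf a)-\mathcal T(\mathsf a_2)\mathcal T(\mathsf a_1)$ is
compact. Hence $\mathcal T(\mathsf a)$ is Fredholm for all $E>E_*$.

By (S1), $\mathcal T(\mathsf a)$ is analytic in $E$ and invertible for large
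$E$. It is then invertible outside a discrete subset of $(E_*,\infty)$, see
\cite[Section XI.8]{GGK}.
\end{proof}

\section{Proof of the theorems}\label{sec:proofs}

\subsection{Theorem \ref{thm:general}}

We apply Lemma \ref{lem:linear} to each $L^m_\pm$ in Proposition
\ref{prop:asymp}. The factor $\mathcal A(L_+(t),L_-(t))$ is slowly varying,
because $\mathcal A$ is Lipschitz and bounded below. Therefore
$e^{\omega_0t}Z(t)$ is regularly varying with index $-\gamma$, where $\gamma$
is given by \eqref{eq:gamma}. All the coefficients $2m+1\mp2\theta$ in that
formula are positive. If the spaces $L^m_\pm$ lie in a finite sum of
eigenspaces of $\Theta$, then $\ell$ has a finite positive limit. This is
always the case for $d=1$.

Since $e^{\omega_0t}Z(t)$ does not grow exponentially, $\mu$ has no mass below
$\omega_0$. Karamata's Tauberian theorem \cite[Section 1.7]{BGT} completes
(i). Part (iii) follows from Lemma \ref{lem:high} and Propositions
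\ref{prop:factor} and \ref{prop:decoupling}.

For (ii), let $E$ be generic. The numbers $n_{L,A}(\theta)$ are nondecreasing
in $L$, and they do not change when an invertible function of $A$ is applied
to $L$. So \eqref{eq:lower} gives
\begin{equation}\label{eq:strings}
n^m_\pm(\theta)\leq n_\pm^{m-1}(\theta),\qquad m\geq1 .
\end{equation}
Suppose that $\theta\neq0$ or $d=1$, so that the spectrum of $\Theta$ does not
accumulate at $\theta$. The projection $\1(\Theta=\theta)$ maps
$L_+^0\cap\Ran\1(\Theta\leq\theta)$ onto a space of dimension $n^0_+(\theta)$,
and $L_-^0\cap\Ran\1(\Theta\geq\theta)$ onto a space of dimension
$n_-^0(\theta)$. The two images are orthogonal by \eqref{eq:exclusion}. Hence
\begin{equation}\label{eq:room}
n^0_+(\theta)+n_-^0(\theta)\leq\#\{j:\theta_j=\theta\}.
\end{equation}
For $\theta=0$ and $d\geq2$ this holds too, since the right-hand side is
infinite by convention.

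By \eqref{eq:strings}, the orders $m$, counted with multiplicities
$n^m_\pm(\theta)$, can be arranged into $n^0_\pm(\theta)$ strings of the form
$\{0,1,\dots,n-1\}$. By \eqref{eq:room}, we can attach to each string its own
index $j$ with $\theta_j=\theta$. Put $\nu_j=\theta_j\mp n$ for these indices,
and $\nu_j=\theta_j$ for the others. A string contributes to \eqref{eq:gamma}
the amount
\begin{equation}\label{eq:square}
\sum_{m=0}^{n-1}(2m+1\mp2\theta_j)=(\theta_j\mp n)^2-\theta_j^2 .
\end{equation}
Thus $\gamma=\sum_j\nu_j^2$. Finally
$\sum_j\nu_j=\Tr\Theta+\dim D_--\dim D_+=\mathcal Q(E)-q$ by Lemma
\ref{lem:friedel}.\qed

\subsection{Theorem \ref{thm:radial}}

Let $E$ be generic. The spaces $D_\pm$ are the direct sums of the
$D_\pm\cap\h_j$, whose dimensions we denote by $d_j^\pm$. For $f\in\h_j$, the
function $w_f$ takes its values in $\mathbb CY_j$. So exactly $d^\pm_j$ orders
of vanishing occur in $D_\pm\cap\h_j$, and $L^m_\pm$ is spanned by those $Y_j$
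for which the order $m$ occurs.

By \eqref{eq:lower} these orders are $0,1,\dots,d_j^\pm-1$. By
\eqref{eq:exclusion}, $Y_j$ cannot belong to both $L_+^0$ and $L^0_-$, so
$d_j^+d_j^-=0$. Now \eqref{eq:gamma}, \eqref{eq:square} and Lemma
\ref{lem:friedel} give
\[
\gamma=\sum_j(\theta_j+d_j^--d_j^+)^2
=\sum_j\Big(\frac{\delta_j(E)}\pi-q_j\Big)^2 .
\]
The spaces $L^m_\pm$ are spanned by finitely many eigenvectors of $\Theta$, so
$\ell$ has a finite positive limit. The statement about $\mu$ follows from
Theorem \ref{thm:general}(i).\qed

\begin{remark}\label{rem:exc}
Exceptional energies do occur. Take $V=0$ and $\Phi=\mathbb C\varphi$ with
$\varphi$ radial. Then $Z(t)$ is proportional to
$\int_E^\infty e^{-t(\lambda-E)}\|\varphi^0(\lambda)\|^2\rd\lambda$. Hence
$\gamma=2m+1$ if $\varphi^0$ has a zero of order $m$ at $E$, in agreement with
\eqref{eq:gamma}.
\end{remark}

\begin{remark}\label{rem:slow}
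A pure power law can fail without symmetry. Let $d\geq2$, let $V\geq0$ be
radial and nonzero, and let $E>E_*$, so that $\theta_j=\delta_j/\pi<0$ for all
$j$. Let $\Phi=\mathbb C\varphi$, where $\varphi$ has nonzero components
$\varphi_j$ in infinitely many partial waves. By Lemma \ref{lem:high},
$Q:\Ran P\to\h_-$ is bijective. So $D_-=0$, and $D_+$ is spanned by one vector
$f$, whose $j$-th component is the excess particle for $\mathbb C\varphi_j$.
If $E$ is generic for each $\mathbb C\varphi_j$, the proof above shows that
$w_f(E)=\sum_jv_jY_j$ has infinitely many nonzero coefficients. Then
$\gamma=\Tr\Theta^2+1$, and by Proposition \ref{prop:asymp},
$\ell(t)\asymp\sum_j|v_j|^2t^{2\theta_j}$ tends to $0$.
\end{remark}

\appendix
\section*{Appendix}
\addcontentsline{toc}{section}{Appendix}

\noindent\textbf{The spectral measure.} We justify \eqref{eq:Z}. Let
$B=h_0P$. By (S4) and
\[
e^{-th}e^{th_0}P-P=-\int_0^te^{-sh}Ve^{sh_0}P\,\rd s,
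\]
the operator $\Pi(e^{-th}-e^{-tB})\Pi$ is trace class, and continuous in
$t\geq0$ for the trace norm. So $Z$ is well defined and continuous, with
$Z(0)=1$.

Identify $\Ran P$ with $L^2((0,E);\cN)$. Let $P_n$ project on the functions
that are constant on each of $2^n$ equal subintervals, with values in the span
of the first $n$ vectors of a basis of $\cN$ (all of them if $n>\dim\cN$). Put
$\Pi_n=P_n+\Pi-P$ and $B_n=\Pi_nB\Pi_n$. Then $\Pi_n\to\Pi$ strongly. Two
applications of Duhamel's formula give
\[
\|\Pi_n(e^{-tB}-e^{-tB_n})\Pi_n\|_1\leq C_t\|(1-\Pi_n)B\Pi_n\|_2^2
\leq C_t\,nE^22^{-n}.
\]
Consequently, for every $t\geq0$,
\[
e^{t\Tr B_n}\,\dt{\Ran\Pi_n}(e^{-th})\longrightarrow Z(t).
\]
The left-hand side is the Laplace transform of a probability measure $\mu_n$:
the spectral measure of the many-body operator $\sum_ih^{(i)}-\Tr B_n$ in the
Slater determinant of $\Ran\Pi_n$. Let $\mu$ be a vague limit point of
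$(\mu_n)$. For $t>0$ the function $e^{-t\omega}$ vanishes at $+\infty$, and it
is uniformly integrable because the transforms at $2t$ are bounded. Hence
$Z(t)=\int e^{-t\omega}\mu(\rd\omega)$. Letting $t\to0$ shows that $\mu$ has
mass one.

\begin{thebibliography}{99}

\bibitem{AL} I. Affleck and A. W. W. Ludwig, \emph{The Fermi edge singularity
and boundary condition changing operators}, J. Phys. A 27 (1994), 5375--5392.

\bibitem{An} P. W. Anderson, \emph{Infrared catastrophe in Fermi gases with
local scattering potentials}, Phys. Rev. Lett. 18 (1967), 1049--1051.

\bibitem{Ba} E. Basor, \emph{A localization theorem for Toeplitz
determinants}, Indiana Univ. Math. J. 28 (1979), 975--983.

\bibitem{BC} E. Basor and Y. Chen, \emph{The X-ray problem revisited},
J. Phys. A 36 (2003), arXiv:math-ph/0302032.

\bibitem{BEV} E. Basor, T. Ehrhardt and J. A. Virtanen, \emph{Asymptotics of
block Toeplitz determinants with piecewise continuous symbols},
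arXiv:2307.00825.

\bibitem{BGT} N. H. Bingham, C. M. Goldie and J. L. Teugels, \emph{Regular
variation}, Cambridge University Press, 1987.

\bibitem{BF} P. Bourgade and H. Falconet, \emph{Liouville quantum gravity from
random matrix dynamics}, arXiv:2206.03029.

\bibitem{CN} M. Combescot and P. Nozi\`eres, \emph{Infrared catastrophy and
excitons in the X-ray spectra of metals}, J. Physique 32 (1971), 913--929.

\bibitem{FP} R. L. Frank and A. Pushnitski, \emph{The spectral density of a
product of spectral projections}, J. Funct. Anal. 268 (2015), arXiv:1409.1206.

\bibitem{Ge} M. Gebert, \emph{The asymptotics of an eigenfunction-correlation
determinant for Dirac-$\delta$ perturbations}, J. Math. Phys. 56 (2015),
072110.

\bibitem{GKMO} M. Gebert, H. K\"uttler, P. M\"uller and P. Otte, \emph{The
exponent in the orthogonality catastrophe for Fermi gases}, J. Spectr. Theory
6 (2016), arXiv:1407.2512.

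\bibitem{GGK} I. Gohberg, S. Goldberg and M. A. Kaashoek, \emph{Classes of
linear operators, Vol. I}, Birkh\"auser, 1990.

\bibitem{Ho} J. J. Hopfield, \emph{Infrared divergences, X-ray edges, and all
that}, Comments Solid State Phys. 2 (1969), 40.

\bibitem{KR} J. Kellendonk and S. Richard, \emph{On the structure of the wave
operators in one dimensional potential scattering}, Math. Phys. Electron. J.
14 (2008).

\bibitem{Ma} G. D. Mahan, \emph{Excitons in metals: infinite hole mass},
Phys. Rev. 163 (1967), 612--617.

\bibitem{MAB} B. Muzykantskii, N. d'Ambrumenil and B. Braunecker, \emph{Fermi
edge singularity in a non-equilibrium system}, Phys. Rev. Lett. 91 (2003),
arXiv:cond-mat/0304583.

\bibitem{ND} P. Nozi\`eres and C. T. De Dominicis, \emph{Singularities in the
X-ray absorption and emission of metals. III. One-body theory exact solution},
Phys. Rev. 178 (1969), 1097--1107.

\bibitem{OT} K. Ohtaka and Y. Tanabe, \emph{Theory of the soft-X-ray edge
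problem in simple metals: historical survey and recent developments},
Rev. Mod. Phys. 62 (1990), 929--991.

\bibitem{Pu1} A. Pushnitski, \emph{The scattering matrix and the differences
of spectral projections}, Bull. Lond. Math. Soc. 40 (2008), 227--238.

\bibitem{Pu2} A. Pushnitski, \emph{The Birman--Schwinger principle on the
essential spectrum}, J. Funct. Anal. 261 (2011). Theorem numbers refer to
arXiv:0911.2134.

\bibitem{SW} G. Segal and G. Wilson, \emph{Loop groups and equations of KdV
type}, Publ. Math. IH\'ES 61 (1985), 5--65.

\bibitem{Si} B. Simon, \emph{Trace ideals and their applications}, second
edition, American Mathematical Society, 2005.

\bibitem{Ya} D. R. Yafaev, \emph{Mathematical scattering theory: analytic
theory}, American Mathematical Society, 2010.

\bibitem{YY} K. Yamada and K. Yosida, \emph{Orthogonality catastrophe for a
system of interacting electrons. III}, Prog. Theor. Phys. 68 (1982), 1504.

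\end{thebibliography}
\end{document}
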